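\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\title{Log-Space Algorithm for the Planar Graph Reachability Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\operatorname{par}}

\begin{document}
\maketitle

\begin{abstract}
Given a directed graph and two vertices $s$ and $t$, the reachability problem asks whether some path leads from $s$ to $t$. The best published polynomial-time algorithms need $\widetilde O(\sqrt n)$ space on $n$-vertex planar graphs and $O(n^{1/4+\eps})$ space on grid graphs. Without a time bound, Savitch's algorithm needs $O(\log^2 n)$ space. We prove that reachability in directed planar graphs can be decided deterministically in $O(\log n)$ space, and hence in polynomial time. The problem is therefore complete for the class L.
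\end{abstract}

\section{Introduction}

Reachability in directed graphs is complete for nondeterministic log-space, NL, whereas reachability in undirected graphs is in deterministic log-space, L \cite{Rei}. Savitch's algorithm \cite{Sav} solves the directed problem in $O(\log^2 n)$ space, but not in polynomial time. The most economical polynomial-time algorithm known, due to Barnes, Buss, Ruzzo and Schieber \cite{BBRS}, needs $n/2^{\Theta(\sqrt{\log n})}$ space.

Directed planar graphs are the most studied case between these two problems. In polynomial time, Imai et al.\ \cite{Imai} achieved $O(n^{1/2+\eps})$ space and Asano et al.\ \cite{Asano} achieved $\widetilde O(\sqrt n)$. For grid graphs, Ashida and Nakagawa \cite{AN} obtained $\widetilde O(n^{1/3})$, which Jain and Tewari \cite{JT} lowered to $O(n^{1/4+\eps})$. Chakraborty and Tewari \cite{CT} obtained $O(n^\eps)$ for layered planar graphs. Planar reachability is hard for L \cite{ABCDR} and lies in unambiguous log-space \cite{BTV}. It was known to be in L for acyclic planar graphs with few sources \cite{ABCDR,SBV,SV}. Membership in L was left open in \cite{ABCDR} even for grid graphs whose edges all point north or east. We show that the whole planar problem is in L.

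Like Ashida and Nakagawa, we replace the graph by a smaller structure that is never stored. Their replacement is made once, and ours is repeated $O(\log n)$ times. Several ingredients have precedents. Our two systems of curves extend the two depth-first orders that describe reachability in a planar graph with one source and one sink \cite{Kam}; see \cite{KMSW} for such curves. Guattery and Miller \cite{GM} used the Poincar\'e index formula to contract planar acyclic graphs in parallel. Stolee and Vinodchandran \cite{SV} compressed such graphs to a size governed by the number of sources. The recursion with one pebble and few bits per level follows Reingold \cite{Rei}. The reuse of occupied memory comes from Ben-Or and Cleve \cite{BC}, Buhrman et al.\ \cite{BCKLS} and Cook and Mertz \cite{CM20,CM24}.

We use the following results without proof.

\begin{theorem}\label{thm:tools}
Connected components, paths and spanning forests of undirected graphs, and embeddings of planar graphs, are computable in log-space {\rm\cite{Rei,NT,AM}}. Directed planar reachability is log-space reducible to the case in which $s$ and $t$ lie on a common face {\rm\cite{ABCDR}}.
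\end{theorem}

\begin{theorem}[\cite{LT}]\label{thm:sep}
For every $0<\eta<1$, one can delete at most an $\eta$ fraction of the edges of a planar graph of bounded degree so that every remaining component has $O(1/\eta^2)$ vertices.
\end{theorem}

\section{Preliminaries and an Outline of the Algorithm}

Graphs may have loops and parallel edges, and $|G|$ is the number of edges of $G$. The input has $n$ vertices, and we may assume that $n$ is large. \emph{Bounded} means bounded by a constant independent of the input. On a sphere, the winding numbers of a closed curve are defined up to a common additive constant. We use only their differences.

\medskip\noindent\underline{Computational Model}

\medskip\noindent
We use deterministic Turing machines with a read-only input and count work space in bits. A constant number of log-space computations can be composed by recomputing intermediate results on demand. Composing $\Theta(\log n)$ of them in this way costs $\Theta(\log^2 n)$ space, so our repeated transformation must have a much more restricted form.

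\medskip\noindent\underline{Outline of the Algorithm}

\begin{enumerate}
\item We keep only the singular places of the plane graph. These are its \emph{poles} (sources, sinks and faces bounded by directed cycles) and its saddles. They are joined by a blue and a red system of curves, each without crossings. The resulting \emph{skeleton} has bounded degree. It does not record where blue crosses red, and all that we retain of this is a table of winding numbers. A constant fraction of the poles admit a simplification of bounded size (Section~\ref{sec:trans}).
\item We apply these simplifications in parallel. After $O(\log n)$ rounds nothing is left but the answer (Section~\ref{sec:par}).
\item We simulate the rounds recursively, with an amortized constant number of stack bits for each round (Section~\ref{sec:sim}).
\end{enumerate}

\begin{theorem}\label{thm:main}
Directed planar graph reachability can be decided deterministically in $O(\log n)$ space, and hence in polynomial time.
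\end{theorem}

The log-space reductions to the planar case by Kyn\v cl and Vysko\v cil \cite{KV} and by Thierauf and Wagner \cite{TW} give the following.

\begin{corollary}
Directed reachability is in {\rm L} for graphs embedded on any fixed surface, for $K_{3,3}$-minor-free graphs, and for $K_5$-minor-free graphs.
\end{corollary}

\section{Graph Transformation}\label{sec:trans}

\subsection{Tiling}

Picture an edge pointing upward inside a quadrilateral. The corners $\sS,\sE,\sN,\sW$ are its tail, right face, head and left face. We generalize this picture to allow several tails and heads.

\begin{definition}
A \emph{tile of order $m\ge1$} is a $4m$-gon whose corners are labeled $\sS,\sE,\sN,\sW,\sS,\ldots$ anticlockwise. It is declared to be a \emph{ring} or a \emph{star}. A \emph{tiling} is obtained by gluing the sides of finitely many tiles in pairs, respecting orientation, so that:
\begin{enumerate}
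\item the result is a disjoint union of spheres;
\item each \emph{node} (a point where corners meet) is either \emph{primal}, with only labels $\sS,\sN$, or \emph{dual}, with only labels $\sE,\sW$;
\item around each node the label changes either never (a \emph{pole}) or exactly twice (a \emph{regular} node).
\end{enumerate}
At most one tile, of order $1$, is the \emph{query tile}.
\end{definition}

A tiling defines a directed graph $D$ on its primal nodes. A star has an edge from each $\sS$ corner to each $\sN$ corner. A ring has edges from each $\sS$ corner to the nearest $\sN$ corner in either direction only. For $m\le2$ the two kinds agree, and we do not distinguish them. The \emph{value} of the tiling is $1$ if the edge of the query tile lies on a directed cycle of $D$, and $0$ otherwise.

To \emph{turn} a tiling is to relabel $\sW\to\sS\to\sE\to\sN\to\sW$ and to exchange rings and stars. By turning we can make any given pole an $\sS$-pole, that is, a source of $D$.

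A \emph{group} is a maximal run of equally labeled corners around a node. A \emph{seam} is a glued pair of sides. We call the sides $\sS\sE$ and $\sN\sW$ \emph{red}, and the sides $\sN\sE$ and $\sS\sW$ \emph{blue}. Orientation forces every seam to have one side of each color. The label therefore changes across a seam at exactly one of its two ends, which we call its \emph{owner}. There are four kinds of seams:
\[
\begin{array}{c|cccc}
 &\text{right}&\text{left}&\text{bottom}&\text{top}\\\hline
\text{red side}&\sS\sE&\sN\sW&\sS\sE&\sN\sW\\
\text{blue side}&\sN\sE&\sS\sW&\sS\sW&\sN\sE\\
\text{owner}&\text{primal}&\text{primal}&\text{dual}&\text{dual}
\end{array}
\]
A regular primal node owns one right and one left seam, with its $\sS$-group above them and its $\sN$-group below. A regular dual node owns one bottom and one top seam, with its $\sE$-group on their left and its $\sW$-group on their right. A pole owns no seam.

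\begin{lemma}\label{lem:tiling}
{\rm(a)} Turning complements the value.
{\rm(b)} Planar reachability is log-space reducible to computing the value of a tiling.
{\rm(c)} A sphere with tiles of orders $m_1,\ldots,m_k$ has $2+\sum_i(m_i-1)$ poles.
\end{lemma}

\begin{proof}
(a) Draw a tile of order $1$ as one edge, and any other ring as the cycle formed by its $2m$ edges. Draw any other star as a new vertex with edges from its $\sS$ corners and to its $\sN$ corners. On each sphere this gives a connected plane graph with the reachability of $D$. Its dual, with edges directed from left to right, is the drawing of the turned tiling. An edge lies on a directed cycle exactly when it lies in no directed cut, that is, when its dual edge lies on no directed cycle. This argument does not use condition 3.

(b) By Theorem~\ref{thm:tools} we may assume that the graph is connected and embedded with $s$ and $t$ on one face. Add the query edge $(t,s)$ in that face. Joining each vertex to the faces at its angles cuts the sphere into tiles of order $1$, one for each edge. Only condition 3 can fail.

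If a primal node owns $2m\ge4$ seams, slit them all open. The node falls apart into its $2m$ groups, around a hole with $4m$ sides. Fill the hole with a star whose $\sS$ corners meet the $\sN$-groups. The $2m$ new nodes are regular, each new corner at a dual node has the label of its neighbors, and the value is unchanged. Then turn the tiling, do the same again, and turn it back.

(c) There are $2\sum m_i$ seams, hence $\sum m_i$ regular nodes. Apply Euler's formula.
\end{proof}

\subsection{Skeleton}

The query tile and all tiles of order at least $2$ are \emph{marked}. Other tiles are marked only temporarily, in Section~\ref{sec:ops}. A sphere without a marked tile is deleted. The \emph{core} of a marked tile is a slightly smaller copy of it. The boundary of the core is its \emph{rim}. The rim carries a vertex for each corner, and a vertex called a \emph{port} for each side.

We draw blue segments of three kinds:
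\begin{itemize}
\item in each unmarked tile, between the midpoints of its two blue sides;
\item in each marked tile, from the midpoint of each blue side to its port;
\item along each seam, from its midpoint to its owner.
\end{itemize}
Exactly two segments meet at each midpoint and at each regular node. The segments thus form disjoint closed curves, which we discard, and disjoint arcs between blue ports, which we call \emph{blue links}. The cores and the blue links divide the spheres into \emph{blue regions}. An arc of a rim between consecutive blue ports is a \emph{blue wedge}. Each corner of a marked tile lies on one blue wedge. The red notions are defined in the same way, and turning exchanges the colors.

\begin{lemma}\label{lem:region}
Every region is a disc containing exactly one pole or an annulus containing no pole.
\end{lemma}

\begin{proof}
Remove the cores and cut along all blue curves, including the closed ones. Each tile falls into pieces, one for each red side. A piece has two corners, and the halves of the pieces at the corners of one group fit together into a disc. So the cut surface is a thickening of the graph $F$ whose vertices are the groups and whose edges are the red sides.

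Direct each red side away from the owner of its seam. A group at a regular node is bounded by two owned seams, and its own side is red on exactly one of them. It therefore has out-degree $1$, while a pole has out-degree $0$. Hence a component of $F$ is a tree directed toward a pole, or has one cycle and no pole. Its thickening is a disc or an annulus, respectively. Gluing back along the closed curves preserves the statement, since two discs glued together would form a sphere without a marked tile.
\end{proof}

In each disc region we draw a \emph{wire}, a curve from the pole to a corner on the boundary. In each annular region we draw a wire between corners on its two boundary circles. Thus one wire ends on each boundary circle.

\begin{definition}
The \emph{skeleton} $K$ is the undirected graph whose vertices are the rim vertices and the poles. Its edges are the links and wires of both colors, and a blue and a red copy of each rim edge. Its labels record the roles of the vertices and edges, the corner labels, the kinds of the tiles, the query tile, and the cyclic order of the edges of each color at each vertex. The type of a pole is not recorded.

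A \emph{table} $\omega$ assigns an integer $\omega(x,e)$ to each vertex $x$ and oriented edge $e$. It changes sign when $e$ is reversed, and extends to walks by summation. A tiling with skeleton $K$ \emph{realizes} $(K,\omega)$ if, for every closed walk $C$ of $K$ and all corners $x,y$ of $K$ on the sphere of $C$, the number
\[
\omega(x,C)-\omega(y,C)
\]
is the winding number of $C$ around the core of $x$ minus that around the core of $y$.
\end{definition}

The skeleton has bounded degree, and each of its color classes is a plane graph. Let $\Phi$ be the sum of $m-1$ over the marked tiles, where $m$ is the order, plus $1$ if there is a query tile. The orders of the marked tiles sum to at most $2\Phi$, so $|K|=O(\Phi)$. A pole is \emph{light} if its two regions have at most $16$ wedges in total.

\begin{lemma}\label{lem:init}
{\rm(a)} From a tiling one can compute in log-space a pair $(K,\omega)$ that it realizes, with polynomially bounded entries.
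{\rm(b)} There are at least $\Phi/2$ light poles.
\end{lemma}

\begin{proof}
(a) Subdivide the tiles so that all rims and segments run along edges. Find the links by following them, and the regions and wires by Theorem~\ref{thm:tools}. Only the homotopy class of a wire matters, so any walk inside its region will do. Fix a rooted spanning tree of the dual of each subdivided sphere. For a corner $x$, let $\omega(x,e)$ be the signed number of crossings of $e$ with the tree path from the core of $x$ to the root. For other vertices let it be $0$.

(b) There are at least $\Phi$ poles by Lemma~\ref{lem:tiling}(c). There are at most $8\Phi$ wedges, and each borders a region of at most one pole.
\end{proof}

\subsection{Finding the Corners at a Pole}

From now on the algorithm sees only $(K,\omega)$. In the proofs we are free to choose a convenient tiling behind it. A tiling is \emph{tight} if no unmarked tile has a corner at a pole.

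\begin{lemma}\label{lem:tight}
If a tiling realizes $(K,\omega)$, then so does a tight tiling with the same value.
\end{lemma}

\begin{proof}
Suppose that an unmarked tile $X$ has a corner at a pole, say its $\sS$ corner. We show how to remove $X$. The seams at its sides $\sS\sW$ and $\sS\sE$ are owned by their dual ends. If the seam at $\sN\sW$ or $\sN\sE$ is also owned by its dual end, then the $\sW$ or $\sE$ corner is a group by itself. Otherwise the $\sN$ corner is. After turning, we may assume that the $\sN$ corner of $X$ is a whole group at a regular node $v$, and that some other corner of $X$ is at a pole.

\emph{Case 1: the $\sS$ corner of $X$ is not at $v$.} Collapse $X$ by folding $\sN\sE$ onto $\sS\sE$ and $\sN\sW$ onto $\sS\sW$. In $D$ this contracts the only edge entering $v$, which preserves the value. The $\sS$-group of $v$ takes the place of the $\sS$ corner of $X$. The $\sE$ and $\sW$ corners of $X$ leave groups that contain other corners. So regular nodes remain regular and poles remain poles.

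\emph{Case 2: the $\sS$ corner of $X$ is at $v$.} Then the pole is at a dual corner, say $\sE$; the case of $\sW$ is its mirror image. Both $\sS\sE$ and $\sN\sE$ lie on the right seam of $v$, so they are glued to each other. Remove $X$ and glue together the former partners of $\sN\sW$ and $\sS\sW$. In $D$ this deletes a loop. The node $v$ becomes an $\sS$-pole and replaces the pole enclosed by $X$. The red curve through $X$ was a closed curve around that pole, and it disappears.

Any other curve through $X$ crossed $X$, ran to $v$, and left along the other seam owned by $v$. It now skips this detour, and no other curve changes. The collapse is the identity on the cores, and maps each link to the new link up to a piece traversed back and forth. The regions correspond, with their poles, and we carry the wires along. Hence $K$ and the winding numbers of its closed walks are unchanged. Repeating this gives a tight tiling.
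\end{proof}

Let $u$ be a pole. A corner $y$ of $K$ is a \emph{candidate} for $u$ if it lies on the boundary of both regions of $u$. Define a closed walk $C_y$ as follows. Go from $y$ along the boundary of the blue region to the blue wire, and along this wire to $u$. Return in the same way on red edges.

A candidate need not be a corner at $u$, because the two regions may separate and meet again far away. The table is there to detect this.

\begin{lemma}\label{lem:test}
Let a tight tiling realize $(K,\omega)$. The corners at a pole $u$ are exactly the candidates $y$ such that
\begin{equation}\label{eq:test}
\omega(x,C_y)-\omega(y,C_y)=0\quad\text{for every candidate }x .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $u$ is an $\sS$-pole. In the cut surface of Lemma~\ref{lem:region}, the disc containing $u$ has a wedge on its boundary, by tightness. So this disc is the whole blue region of $u$. Edges of $F$ join $\sS$ with $\sE$ and $\sN$ with $\sW$, so this region has only $\sS$ and $\sE$ corners. Likewise the red region has only $\sS$ and $\sW$ corners. Thus all candidates are $\sS$ corners.

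A corner $y$ at $u$ is a candidate. Both halves of $C_y$ are homotopic, within their discs, to the segment from $y$ to $u$. Hence \eqref{eq:test} holds.

Now let $y$ be a candidate at a node $v_0\ne u$. The blue half of $C_y$ is homotopic to the directed path of $F$ from $v_0$ to $u$. This path
\[
P=(v_0,f_0,v_1,f_1,\ldots,f_{k-1},v_k=u)
\]
leaves each $v_i$ by its right seam and each $f_i$ by its bottom seam, and it repeats no node. Similarly, the red half corresponds to a path $Q$ from $v_0$ to $u$ along left and bottom seams. Let $\psi$ be the winding number of $PQ^{-1}$, as a function on tiles. Write $[P]$ for $1$ if a given seam is in $P$ and for $0$ otherwise, and define $[Q]$ likewise. With a suitable sign convention, $\psi$ increases by
\[
\begin{array}{ll}
[P]&\text{on crossing a right seam downward},\\
{[Q]}&\text{on crossing a left seam downward},\\
{[Q]-[P]}&\text{on crossing a bottom seam from left to right},\\
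0&\text{on crossing a top seam}.
\end{array}
\]

Start in the tile of $y$ and walk alongside $P$. For $i=0,\ldots,k-1$, move right through the $\sS$-group of $v_i$ to its last tile, which has an $\sE$ corner at $f_i$. Then move up through the $\sE$-group of $f_i$, across its top seam, and down through its $\sW$-group. The last tile reached has an $\sS$ corner at $v_{i+1}$. Since $P$ repeats no node, we cross no seam of $P$. Hence $\psi$ never decreases.

If $Q$ uses the bottom seam of $f_{k-1}$, it enters $f_{k-1}$ by a left seam that we have just crossed, so $\psi$ has increased. Otherwise we cross that bottom seam from right to left, which increases $\psi$. In both cases we end in a tile with a corner $x$ at $u$, where $\psi$ is larger than at $y$. By tightness $x$ is a candidate, and \eqref{eq:test} fails.
\end{proof}

The cyclic order of the corners at $u$ is their order along the boundary of its blue region, so it can be read from $K$.

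\subsection{Simplifying at a Pole}\label{sec:ops}

A \emph{local change} of $(K,\omega)$ replaces a part of $K$ of bounded size by another. Each vertex $x$ of the new skeleton has an old vertex $\pa(x)$ as its \emph{parent}. Each edge $e$ has a walk $w(e)$ in the old skeleton, of bounded length and of the color of $e$, between the parents of its ends. The new table is
\begin{equation}\label{eq:update}
\omega'(x,e)=\omega(\pa(x),w(e))+d(x,e),
\end{equation}
where $d$ is bounded and vanishes unless $x$ and $e$ are both in the replaced part. Outside that part, $\pa$ and $w$ are the identity.

\begin{lemma}\label{lem:simplify}
Let a tiling realize $(K,\omega)$, and let $u$ be a light pole. There is a local change near $u$ whose result is realized by a tiling with smaller $\Phi$. If there is a query tile, the change either preserves the value or determines it. The change depends only on a neighborhood of $u$ of bounded radius and on which of the equations \eqref{eq:test} hold.
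\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:tight} and~\ref{lem:test}, we may assume that the tiling is tight and that we know the corners at $u$. There are boundedly many of them.

We use four operations. The last three are described for an $\sS$-pole, and turning gives the other cases. In each operation a new corner has a corner of the same old tile as its parent, and $w(e)$ is homotopic to $e$ outside the cores. Thus \eqref{eq:update} with $d=0$ gives correct winding numbers, except in {\sf Peel}, where we specify $d$.

\medskip\noindent{\sf Unmark}. Let $X$ be a marked tile of order $1$. In each color, join the two links at $X$ along the rim, and delete the rim. If the two links are different, the regions do not change, and a wire ending on $X$ is prolonged along the link to the next corner. If they are the same link, it becomes a closed curve and is discarded. Each of its sides was a whole boundary circle, so a wire ends on each, and we concatenate these two wires. If both come from poles, the sphere has no other marked tile and is deleted.

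\medskip\noindent{\sf Peel}. Let a star of order $m\ge3$ have a corner at $u$. Let $f$ and $f'$ be the corners three sides away from it in the two directions. Cut the star along a path $f,v,f'$ through a new primal node $v$. The part containing the given corner becomes a tile of order $2$ with an $\sS$ corner at $v$. The rest becomes a star of order $m-1$ with an $\sN$ corner at $v$.

The node $v$ is regular. In $D$, the source $u$ loses some edges and some other edges are rerouted through $v$. So the value and $\Phi$ are unchanged. The skeleton gains one link of each color through $v$, and the regions keep their topology and their wires.

Draw both new cores inside the old one. Pushing everything outside the larger tile's core onto the old rim defines the walks. They give correct winding numbers, except around the core of the new tile of order $2$. Join the two new cores by a short segment that crosses the seam $vf$ near $f$. It meets one edge of each rim, and no link or wire. For the corners $x$ of the tile of order $2$, let $d(x,e)$ be the signed crossing number of $e$ with this segment. This supplies the missing difference.

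\medskip\noindent{\sf Split}. Let $c_1,\ldots,c_k$ be some of the corners at $u$, in cyclic order, all on rings. Suppose that they lie on $j$ distinct tiles. Fuse their cores through a small disc around $u$, using one band for each $c_i$. The fused set is a connected planar surface of Euler characteristic $j+1-k$, so it has $k-j+1$ boundary circles. Remove it and cap each circle by the core of a new ring. This gives $k-j+1$ spheres.

In terms of tiles, the sides of $c_i$ and $c_{i+1}$ that face each other now form a corner $c_i'$. It lies at a new pole $u_i$, together with any old corners between $c_i$ and $c_{i+1}$. All seams and links stay the same. In $D$ a source has been split into several sources, which preserves the value. The sum of the orders is unchanged, so $\Phi$ changes by $2j-k-1$.

Each region of $u$ is cut into $k$ discs, one for each $u_i$. Delete the wires of $u$ and give $u_i$ two wires to $c_i'$. Both $u_i$ and $c_i'$ have parent $c_i$, and the new wires have empty walks. A new rim edge that passes from $c_i$ to $c_{i+1}$ gets a walk along the boundary of the region of $u$ of its own color. This walk is homotopic to the path through $u$, because the region is a disc. The change of $K$ does not require knowing $j$.

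\medskip\noindent{\sf Cancel}. Let an $\sS$-pole $p$, with regions of bounded boundary length, have just one corner. Suppose that this corner lies on a ring $X$ of order $m\ge2$. Read the boundary of $X$ clockwise around it:
\[
\begin{array}{ccccccccc}
a&f&o&g&p&g&o'&f'&a'\\
\sS&\sW&\sN&\sE&\sS&\sW&\sN&\sE&\sS
\end{array}
\]
Number these eight sides $1,\ldots,8$; the odd ones are blue. Sides $4$ and $5$ are glued together and form the bottom seam of $g$. So $g$ is regular. Let $z$ be the primal end of its top seam.

Cut off the quadrilaterals $afog$ and $go'f'a'$ as unmarked tiles. Erase $p$ and the seam $gp$. Slit the seam $gz$ open and add the slit to what remains of $X$. The node $g$ falls apart into two regular nodes, $g_1$ with its $\sE$-group and $g_2$ with its $\sW$-group. The tile $X$ becomes a ring of order $m-1$ whose boundary reads $a,g_1,z,g_2,a'$. Thus $\Phi$ decreases by $1$.

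In $D$ we have deleted the source $p$ and added the edges $(a,z)$ and $(a',z)$. The tiles of the $\sE$-group of $g$, taken from bottom to top, give a directed walk $p,o,\ldots,z$. Those of the $\sW$-group give a walk $p,o',\ldots,z$. Since $(a,o)$ and $(a',o')$ are edges, the added edges create no new reachability. So the value is preserved.

Following the curves through the two quadrilaterals and through $g_1,g_2$ gives the new links. The links at ports $1$ and $3$ are joined, and so are those at ports $6$ and $8$. The four new ports, in order, take over the links of ports $5,2,7,4$. Closing the slit again shows that the new connections and rim edges are homotopic to walks along the old rim arc from $a$ through $p$ to $a'$. In particular, we need not know $z$.

It remains to repair the wires. We do this for blue; red is symmetric. Delete the wire of $p$. The disc region $\Omega$ of $p$ lies between ports $3$ and $5$. Joining ports $1$ and $3$ attaches $\Omega$ by a band to the region just before port $1$.
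\begin{itemize}
\item If that region is not $\Omega$, it absorbs $\Omega$ and keeps its topology and its wire.
\item If it is $\Omega$, and the links at ports $1$ and $3$ are different, then $\Omega$ becomes an annulus. Its wire runs from $a$ to the joined link, and along that link to the next corner.
\item If ports $1$ and $3$ have the same link, it becomes a closed curve and is discarded. The wedge between these ports was the only wedge of its boundary circle, so a wire ends there. Prolong this wire to $a$.
\end{itemize}
In the first two cases, a wire ending between ports $1$ and $3$ is prolonged along the joined link to the next corner. Other wires ending on the arc move to the corresponding new corners. We can tell the cases apart because $\Omega$ has a boundary of bounded length.

\medskip
We now combine the operations. Suppose first that the query tile has a corner at $u$. If its label is $\sS$ or $\sN$, the query edge leaves a source or enters a sink, and the value is $0$. Otherwise the value is $1$, by Lemma~\ref{lem:tiling}(a). We record the value and apply {\sf Unmark} to the query tile, which decreases $\Phi$.

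Otherwise, assume that $u$ is an $\sS$-pole. Apply {\sf Peel} until all tiles at $u$ are rings. They all have order at least $2$. There are two cases.

\emph{Case 1: two consecutive $\sS$ corners of some ring are both at $u$.} Apply {\sf Split} to these two corners. Here $j=1$ and $k=2$, so $\Phi$ decreases by $1$.

\emph{Case 2: there is no such pair.} Apply {\sf Split} to all $k$ corners at $u$. Each $u_i$ has a single corner, and the two $\sS$ corners next to it on its ring are not among the $c_l'$. So we can apply {\sf Cancel} to $u_1,\ldots,u_k$ in turn. Each application preserves these properties for the remaining poles, and their regions grow only by absorbing one another. In total $\Phi$ changes by $(2j-k-1)-k\le-1$.

In both cases we finish by applying {\sf Unmark} to the new marked tiles of order $1$. We have used boundedly many local changes near $u$, and their composition is a local change.
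\end{proof}

\section{Apply the Transformation in Parallel}\label{sec:par}

\subsection{Local Algorithm}

We first describe the kind of computation that we can simulate. From here on, $t$ denotes time.

\begin{definition}\label{def:local}
A \emph{local algorithm} produces undirected graphs $\Gamma_0,\ldots,\Gamma_T$ of bounded degree, with tables $\omega_0,\ldots,\omega_T$. The edge ends at a vertex occupy numbered \emph{slots}. Each vertex has a distinct \emph{name} and a label from a fixed finite set. Round $t$ makes $\Gamma_{t+1}$ from $\Gamma_t$ as follows.
\begin{enumerate}
\item Each vertex has boundedly many children, named by appending one digit to its name. They are the vertices of $\Gamma_{t+1}$.
\item Each edge $e$ of $\Gamma_{t+1}$ has a walk $w(e)$ of bounded length in $\Gamma_t$ between the parents of its ends. The table is updated by \eqref{eq:update}, where $d$ is bounded and vanishes unless $\pa(x)$ is within a bounded distance of $w(e)$.
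\item The round uses one of finitely many rules. The rule determines the children of a vertex $v$, with their labels, edges, walks and values of $d$. It sees a ball of bounded radius around $v$, with slots and labels but without names. It also sees a \emph{tag} of bounded length for each vertex of the ball, and the outcomes of boundedly many tests. A \emph{test} asks whether a sum of boundedly many terms $\pm\omega_t(x,e)$, with $x$ and $e$ in the ball, is zero.
\end{enumerate}
Replacing edges repeatedly by their walks gives the \emph{expansion} of an edge to any earlier time. The rounds are divided into \emph{stages} of at most $H$ rounds. Let the current stage begin at time $t_0$. A test returns $\bot$, in place of its answer, exactly when for one of its terms the expansion of $e$ to $\Gamma_{t_0}$ contains an edge at distance more than $H$ from the ancestor of $x$.
\end{definition}

\begin{lemma}\label{lem:sim}
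For fixed rules there is a $\delta>0$ with the following property. Suppose that $H\le\delta\log\log n$ and that there are $O(\log n/\log\log n)$ stages. Suppose that the names in $\Gamma_0$ and the entries of $\omega_0$ have $O(\log n)$ bits, and that $\Gamma_0$, $\omega_0$, the tags and the schedule of rounds are computable in $O(\log n)$ space. Then the labels of $\Gamma_T$ are computable in $O(\log n)$ space.
\end{lemma}

We prove this in Section~\ref{sec:sim}. To use it, we must make most tests return an answer, and we must choose distant poles using only short tags.

\subsection{Clusters}

Before each stage of simplifications we group each color class of the skeleton into clusters. We connect each cluster by an auxiliary tree of small depth. The clusters are built by repeating the following step.

Let $\rho$ be a constant. A \emph{clash} in a graph is a pair of distinct vertices at distance at most $\rho$ with equal tags.

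\begin{lemma}\label{lem:coarse}
For each $\Delta\ge3$ there are constants $\Lambda\ge1$ and $c$ such that the following holds for all large enough $\rho$. One round can turn a plane graph $G$ of degree at most $\Delta$, with $b$ clashes and no isolated vertices, into a plane graph $G'$ of degree at most $3$ and a map $\pi:V(G)\to V(G')$ such that:
\begin{enumerate}
\item each edge $uv$ of $G$ has a \emph{route} from $\pi(u)$ to $\pi(v)$ in $G'$, and the routes use each edge at most $\Lambda$ times in total;
\item $|G'|\le|G|/(4\Lambda)+cb$.
\end{enumerate}
The round can also join a copy of each $v$ to $\pi(v)$. The degrees, the numbers of children and the lengths of the walks are bounded independently of the length of the tags.
\end{lemma}

\begin{proof}
We use small constants $\theta$ and $\eta$, chosen at the end. Constants hidden in $O(\cdot)$ depend only on $\Delta$.

\emph{Parts.} We partition $G$ greedily, as in \cite{HKNO}. Call a set $A$ of unassigned vertices \emph{good} if it is connected, has at most $M$ vertices, and has at most $\eta|A|$ edges to other unassigned vertices. By Theorem~\ref{thm:sep}, for a suitable constant $M=M(\eta)$, disjoint good sets always cover half of the unassigned vertices. Take $\rho\ge2M$.

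A \emph{sweep} goes through the tag values in order. Each unassigned vertex with the current tag that is in no clash takes a good set containing it, if there is one, as a \emph{part}. Sets taken at the same moment are disjoint. A good set stays good until one of its vertices is assigned. So the sweep hits every good set that has a vertex in no clash. If $n'\ge8b$ vertices are unassigned, it therefore assigns at least $n'/(4M)$ of them.

After boundedly many sweeps, $O(\eta|G|+b)$ vertices remain, and each becomes a part by itself. There are $O(\eta|G|+b)$ edges between parts. The remaining steps are done for each part by the vertex that took it, which is the parent of the new vertices. Choices are made in the order given by slot numbers.

\emph{Routes.} By Theorem~\ref{thm:sep}, select at most a $\theta$ fraction of the edges of each part whose deletion leaves connected \emph{blocks} of at most $\mu=\mu(\theta)$ vertices. Let $X$ consist of the selected edges and the edges between parts. In each part choose a spanning tree that contains a spanning tree of each block, and choose a representative of each block.

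Route each edge of $X$ between the representatives of its ends, along itself and the trees of the blocks. Give all other edges empty routes, and delete those that are not tree edges. Each remaining edge is used at most $\lambda=\Delta\mu$ times.

\emph{Contraction.} Suppose that a part contains $x$ ends of edges of $X$. We divide its tree as in \cite{Fre}. Working from the leaves, cut off a subtree as soon as it contains $\lambda$ such ends. Then isolate the branching vertices of the smallest subtree containing all the cut edges. This gives $1+O(x/\lambda)$ subtrees. Each has $O(\lambda)$ ends of edges of $X$ and at most $\Delta$ tree edges leaving it. So the routes visit each subtree $O(\lambda)$ times.

Contract the subtrees, delete loops, and merge parallel edges within the part. By planarity, $O(x/\lambda)$ edges remain within the part. Finally, replace each vertex by a path of vertices of degree at most $3$, respecting the cyclic order of its edges. This is $G'$. Let $\pi(v)$ be the first vertex of the path that replaces the representative of $v$.

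Statement 1 holds with $\Lambda=O(\lambda)$, and $|G'|=O(\theta|G|/\lambda+\eta|G|+b)$. Choose $\theta$ so that the first term is at most $|G|/(8\Lambda)$. This is possible because $\Lambda/\lambda$ is bounded in terms of $\Delta$. Then choose $\eta$ so that the same holds for the second term.
\end{proof}

\subsection{The Rounds}

Let $\Delta$ bound the degree of a skeleton. Fix $\rho$ large enough for Lemma~\ref{lem:coarse}, and so that applications of Lemma~\ref{lem:simplify} at distance more than $\rho$ involve disjoint neighborhoods. The parameters $h$ and $\ell$ are fixed below, with $\ell\ge h$ and $H=2\ell+2$.

Starting from the pair of Lemma~\ref{lem:init}, we alternate between two kinds of stages.

\medskip\noindent\emph{Clustering stage.} The skeleton is copied unchanged in every round. The first round creates $G^0$, the disjoint union of a copy of the blue graph and a copy of the red graph. It joins each vertex of the skeleton to its two copies. Then $\ell$ \emph{coarsening rounds} produce $G^1,\ldots,G^\ell$ by Lemma~\ref{lem:coarse}, keeping all the edges from $v$ to $\pi(v)$. A vertex that becomes isolated in $G^i$ is kept and takes no further part.

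Each vertex of the skeleton now has a blue and a red \emph{root}, its final images under $\pi$. Vertices with a common root are at distance at most $H$. An edge of the skeleton is \emph{cut} if its ends have different roots of its color. Composing the routes, a cut edge has a nonempty route in $G^\ell$. Hence at most $\Lambda^\ell|G^\ell|$ edges are cut.

\medskip\noindent\emph{Simplification stage.} The auxiliary vertices are dropped in the first of its $h$ rounds. In each round, a light pole is \emph{ready} if it is in no clash of the skeleton and none of its tests \eqref{eq:test} returns $\bot$. Going through the tag values in order, choose a maximal set of ready poles at pairwise distance more than $\rho$ in the skeleton. Apply Lemma~\ref{lem:simplify} to all of them. If the value is determined, create an isolated \emph{answer vertex} labeled with it, and copy it in all later rounds.

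\medskip
Simultaneous changes have the same effect as successive ones, and they do not affect one another's tests. So an answer vertex is always correct, whatever the tags are.

Let $\Phi_t$ be the value of $\Phi$ at time $t$. The \emph{active graph} $A_t$ is the current $G^i$ in a coarsening round, and the skeleton otherwise. Let $b_t$ be its number of clashes. In a simplification round, call an edge \emph{affected} if its expansion to the beginning of the stage contains a cut edge, and let $f_t$ be the number of affected edges.

In a term $\omega_t(x,e)$ of \eqref{eq:test}, a path of bounded length and of the color of $e$ leads from $x$ through $e$. If this path has no affected edge, all vertices of its expansion have the same root, and the term does not cause $\bot$. Thus all but $O(b_t+f_t)$ light poles are ready. A maximal set contains a constant fraction of the ready poles. By Lemma~\ref{lem:init}(b),
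\begin{equation}\label{eq:progress}
\Phi_{t+1}\le(1-2\gamma)\Phi_t+c'(b_t+f_t)
\end{equation}
for constants $0<\gamma<1/2$ and $c'$ that do not depend on the length of the tags.

\subsection{Tags}

The tags are computed from a seed of $O(\log n)$ bits, which we shall enumerate. Only a bounded number of its bits are new in each round, and the graph depends on the older ones. Planarity limits this dependence, because it limits which vertices can become close within a few rounds.

For $s\le t$, let $A_{s,t}=A_s$ if $s$ and $t$ are coarsening rounds of the same stage. Otherwise let $A_{s,t}$ be the skeleton at time $s$. This graph has two planar color classes, and each edge of $A_t$ expands to a walk in one of them. There is a constant $C$, independent of the length of the tags, such that a vertex of $A_{s,t}$ has at most $C^{t-s}$ possible names of descendants at time $t$, and an edge occurs in the expansions of at most $C^{t-s}$ edges.

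\begin{lemma}\label{lem:tags}
Let $T=O(\log n)$. For every $\eps>0$ there are tags of bounded length, computable in log-space from the name, the time and a seed $\sigma$ of $O(\log n)$ bits, such that for uniformly random $\sigma$,
\[
\Ex\, b_t\le\sum_{d=1,2,4,\ldots}\eps^d\,\Ex|A_{s(d),t}|,\qquad s(d)=\max(0,t-2d+2).
\]
\end{lemma}

\begin{proof}
Let $B$ be a constant. Let $d_0=O(\log n)$ be a power of two such that all names fit in $2Bd_0$ bits. The seed consists of blocks $\sigma_i$ of $3B$ bits, for $-2d_0<i<T$.

To tag a vertex at time $t$, let $y_{2d_0}$ be its padded name. For $d=d_0,d_0/2,\ldots,1$, let $y_d=Z_d\,y_{2d}$. Here $Z_d$ is the $Bd\times2Bd$ Toeplitz matrix over $\mathbb F_2$ read from the $d$ blocks $\sigma_{t-2d+2},\ldots,\sigma_{t-d+1}$. The tag is $y_1$.

Every clash has a \emph{scale} $d$ at which its two values $y_{2d}$ differ and its two values $y_d$ agree. Fix $d$, write $s=s(d)$, and condition on the blocks before $\sigma_{t-2d+2}$. This fixes $\Gamma_s$ and the map from names to $y_{2d}$, while $Z_d$ is still uniform. So a fixed pair of names forms a clash of scale $d$ with probability at most $2^{-Bd}$.

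Let $a$ be another constant. By Theorem~\ref{thm:sep}, select at most a $2^{-ad}$ fraction of the edges of each color of $A_{s,t}$ whose deletion leaves components of size $O(4^{ad})$ in that color. This selection is made only in the analysis. At most $C^{2d}2^{-ad}|A_{s,t}|$ edges of $A_t$ have a selected edge in their expansions. Each of them lies on boundedly many paths of length at most $\rho$.

For any other path of length at most $\rho$ in $A_t$, the ancestors of its ends are connected through at most $\rho$ small components. The names of its ends therefore belong to a set of $O(4^{a\rho d}C^{4d})|A_{s,t}|$ pairs that is fixed by the conditioning. So the conditional expectation of the number of clashes of scale $d$ is
\[
O\bigl(C^{2d}2^{-ad}+4^{a\rho d}C^{4d}2^{-Bd}\bigr)|A_{s,t}| .
\]
The hidden constant does not depend on $a$, $B$ or $d$. Choosing first $a$ and then $B$ large makes this at most $\eps^d|A_{s,t}|$.
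\end{proof}

\begin{lemma}\label{lem:rounds}
There are tags and a constant ratio $\ell/h$ such that, for every $1\le h\le\log n$, some seed produces an answer vertex within $O(\log n/h)$ stages.
\end{lemma}

\begin{proof}
Let $|K|\le c_0\Phi$ hold for all skeletons. Let $U_t=\Phi_0(1-\gamma)^{r}$, where $r$ is the number of simplification rounds before time $t$. Put $\beta_t=c_0U_t(2\Lambda)^{-i}$ if round $t$ coarsens $G^i$, and $\beta_t=c_0U_t$ otherwise. We prove by induction on time that
\[
\Ex\,\Phi_t\le U_t\qquad\text{and}\qquad \Ex|G^i|\le c_0U_t(2\Lambda)^{-i}
\]
for the current $G^i$, if there is one.

The induction hypothesis gives $\Ex|A_{s,t}|\le(2\Lambda)^{t-s}\beta_t$. By Lemma~\ref{lem:tags},
\[
\Ex\, b_t\le\sum_d(4\Lambda^2\eps)^d\beta_t\le\eps'\beta_t ,
\]
where $\eps'>0$ is as small as we wish.

In a coarsening round, Lemma~\ref{lem:coarse} gives $\Ex|G^{i+1}|\le(1/(4\Lambda)+c\eps')\beta_t\le\beta_t/(2\Lambda)$.

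In a simplification round of a stage that began at time $t_0$,
\[
\Ex f_t\le C^h\Lambda^\ell\,\Ex|G^\ell|\le C^h2^{-\ell}c_0U_{t_0}\le(2C)^h2^{-\ell}\beta_t\le\eps'\beta_t
\]
if $\ell/h$ is large enough. Then \eqref{eq:progress} gives $\Ex\,\Phi_{t+1}\le(1-2\gamma+2c'c_0\eps')U_t\le U_{t+1}$. This completes the induction.

Since $\Phi_0$ is polynomial in $n$, we have $U_T<1$ after $O(\log n)$ simplification rounds. So $\Phi_T=0$ for some seed. For that seed the query tile has disappeared, and hence an answer vertex has been created.
\end{proof}

\section{Simulate the Rounds in Log-Space}\label{sec:sim}

\begin{proof}[Proof of Lemma~\ref{lem:sim}]
We have $T=O(\log n)$, so all names and table entries have $O(\log n)$ bits. We regard unused names as isolated vertices with a blank label.

All levels of the recursion share the following memory:
\begin{itemize}
\item the current time, and scratch space that is free whenever a recursive call is made;
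\item a \emph{pebble}, which is one name of full length; a procedure for time $t$ reads and changes only the prefix that names a vertex of $\Gamma_t$;
\item a vector $Y$ of $k=O(\log n/\log\log n)$ integers of $O(\log\log n)$ bits, initially zero;
\item boundedly many \emph{registers} of $O(\sqrt{\log n})$ bits.
\end{itemize}
Everything else is kept on a stack.

Let $q$ be a power of two with $\log n\le q<2\log n$. Write the names of full length as points of $\{0,\ldots,q-1\}^k$. Below, $p$ is a prime between $\log^3n$ and $2\log^3n$. For an oriented edge $e$ of $\Gamma_t$, let $P_{t,e}$ be the polynomial over $\mathbb F_p$, of degree less than $q$ in each variable, whose value at every name with prefix $x$ is $\omega_t(x,e)$. Its total degree is less than $p-1$.

We construct three procedures for each time $t$.
\begin{itemize}
\item ${\sf Label}_t$ returns the label of the pebbled vertex.
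\item ${\sf Move}_t(a)$ moves the pebble along the edge in slot $a$ and returns the slot at the other end, or reports that the slot is empty. A second call can thus undo it.
\item ${\sf Eval}_t(a,p)$ returns $P_{t,e}(Y\bmod p)$ for the edge $e$ leaving by slot $a$.
\end{itemize}
They work for any contents of $Y$ and of the registers, and restore these contents. For $t=0$ they need only scratch space. Suppose that they use $Z$ bits of stack at the first time $t_0$ of a stage. We show that $Z+O(\log\log n)$ bits suffice up to the end of that stage. Summing over the stages then proves the lemma.

\medskip\noindent\emph{Step 1: nearby entries of $\omega_{t_0}$.}
Let $e$ be an edge at the pebble. Let a vertex $x$ be given by a walk of length at most $H+1$ from the pebble, and pad its name with zeros. As in \cite{CM24}, we use the identity
\[
\omega_{t_0}(x,e)\equiv-\sum_{j=1}^{p-1}P_{t_0,e}(jY+x)\pmod p .
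\]
It holds because $\sum_{j\ne0}j^i=0$ in $\mathbb F_p$ for $0<i<p-1$. For each $j$, walk to $x$, replace $Y$ by $jY+x$, walk back, and call ${\sf Eval}_{t_0}$. Then walk to $x$ again, undo the replacement, and return. This needs $O(\log\log n)$ further bits of stack.

Different stages use different primes, so the replacement acts only on residues:
\[
Y_i\ \mapsto\ p\lfloor Y_i/p\rfloor+\bigl((jY_i+x_i)\bmod p\bigr).
\]
It is invertible and changes $Y_i$ by less than $p$. Each stage has at most one replacement pending. So the entries of $Y$ remain $O(\log^4 n)$.

\medskip\noindent\emph{Step 2: short values.}
A \emph{trial} is a prime $p$ together with a hash function $g$ from names at time $t_0$ to strings of $\lfloor\frac18\log\log n\rfloor$ bits. To choose $g$, take $\alpha,\alpha'$ in a field of characteristic $2$ and size $\Theta(\log^2n)$. Read a name as a polynomial over $\mathbb F_2$, evaluate it at $\alpha$, multiply by $\alpha'$, and truncate. A trial has $O(\log\log n)$ bits, and two distinct names collide with probability $O(\log^{-1/8}n)$.

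The \emph{fingerprint} of a vertex is the hash of its ancestor at time $t_0$, followed by the digits appended since then. For small $\delta$ it has at most $\frac14\log\log n$ bits. It can be computed from the pebble in scratch space.

Each oriented edge $e$ gets an \emph{array} with entries in $\mathbb F_p\cup\{\bot\}$, indexed by the fingerprints $\varphi$ of full length. At time $t_0$, take the first vertex $x$ within distance $H$ of $e$ whose hash begins $\varphi$. The entry is $\omega_{t_0}(x,e)\bmod p$, or $\bot$ if there is no such vertex. We compute it by enumerating walks and using Step 1.

At later times we follow \eqref{eq:update}. Add the arrays of the edges of $w(e)$, where any sum containing $\bot$ is $\bot$. Then add $d(x,e)$ at all indices that extend the fingerprint of $x$, for each of the boundedly many relevant $x$.

In a trial, we decide whether two walks end at the same vertex by comparing fingerprints. We evaluate a test by looking up the padded fingerprint of $x$ in the array of $e$, for each term.

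\medskip\noindent\emph{Step 3: a trial with a bounded number of bits per round.}
Even a fingerprint is too long to keep on the stack in every round, so we compute in the registers, following \cite{BC,CM20}. Encode a fingerprint as a unit vector over $\mathbb F_2$. Split each array entry into boundedly many pieces of at most $\frac14\log\log n$ bits, and encode each piece as a unit vector. The code of an array has $O(\sqrt{\log n})$ bits.

Any function of boundedly many unit vectors agrees with a multilinear map: sum, over all tuples of positions, the product of the corresponding coordinates times the function value. The same holds for looking up an entry, by also summing over the index. So each comparison, test and array update of Step 2 is a multilinear map $\mathcal M$ of boundedly many codes $a_1,\ldots,a_\kappa$, possibly repeated. It can be evaluated on arbitrary vectors in scratch space. For all register contents $z_1,\ldots,z_\kappa$ we have, over $\mathbb F_2$,
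\[
\mathcal M(a_1,\ldots,a_\kappa)=\sum_{\xi\in\{0,1\}^\kappa}\mathcal M(z_1+\xi_1a_1,\ldots,z_\kappa+\xi_\kappa a_\kappa).
\]
Suppose that we can add each $a_i$ to any chosen register and leave the others unchanged. Then we can do the same with $\mathcal M(a_1,\ldots,a_\kappa)$. For each $\xi$, add the indicated codes to $\kappa$ registers other than the target, add the value of $\mathcal M$ to the target, and add the codes again to remove them. Only boundedly many bits are held during the calls. To learn the outcome of a comparison or test, read its boundedly many target bits before and after the addition, and then undo it.

We now define, round by round, the trial versions of ${\sf Label}$ and ${\sf Move}$, and a procedure that adds the array of an edge to a register. To apply a rule, explore the ball by walks of bounded length, returning after each one. Perform the comparisons and tests as above. Then read the label, follow the walk $w(e)$, or update the array, as required.

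A bad trial may give wrong outcomes, but it must not lose the pebble. If the rule meets data that it does not cover, it creates nothing. Moreover, we accept an edge only if the rule at the far end of its walk proposes the reverse walk and the same two slots. Then, by induction, every move can be undone in every trial. With correct outcomes these precautions change nothing.

A call for time $t+1$ makes boundedly many calls for time $t$ and holds boundedly many bits. The trial itself is stored once. So the trial procedures use $Z+O(H+\log\log n)$ bits of stack.

\medskip\noindent\emph{Step 4: exact answers.}
Fix a call of ${\sf Label}_t$ or ${\sf Move}_t$ in this stage, and consider its execution with all outcomes correct. The vertices and tests that occur in it do not depend on the trial, and there are $2^{O(H)}$ of them. Let $J$ be the set of vertices of $\Gamma_{t_0}$ within distance $H+1$ of their ancestors. For small $\delta$, both $|J|$ and the number of tests are at most $\log^{1/20}n$.

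Call a trial \emph{good} if $g$ is injective on $J$ and $p$ divides none of the nonzero sums that are tested. Each sum has $O(\log n)$ prime factors, so all but an $o(1)$ fraction of the trials are good. In a good trial all comparisons are correct. By induction from \eqref{eq:update}, each array entry that is looked up is $\omega_t(x,e)\bmod p$, except that it is $\bot$ exactly when Definition~\ref{def:local} prescribes this. So a good trial gives the correct result.

For ${\sf Label}_t$ we take the majority over all trials. For ${\sf Move}_t$, we can find any one bit of the destination and its slot, in any trial, by moving, reading the bit and moving back. So we can compute the majority of each bit. We search for a trial that agrees with all these majorities, and make the move with it. The counters have $O(\log\log n)$ bits.

\medskip\noindent\emph{Step 5: the procedure ${\sf Eval}$.}
Interpolation is linear, so \eqref{eq:update} gives
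\[
P_{t+1,e}=\sum_{e'\in w(e)}P_{t,e'}+\sum_x d(x,e)\,I_x ,
\]
where $I_x$ interpolates the indicator function of the names with prefix $x$. The value $I_x(Y)$ is computable in scratch space by Lagrange's formula. We unfold this recursion down to time $t_0$. It needs one accumulator and boundedly many bits for each round. The moves, walks and values of $d$ are obtained exactly, by Step 4. This again uses $Z+O(\log\log n)$ bits of stack.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:tiling} and~\ref{lem:init}, the initial pair $(K,\omega)$ is computable in log-space. Fix the rules and the ratio $\ell/h$ as in Lemma~\ref{lem:rounds}, and take $\delta$ from Lemma~\ref{lem:sim}. Choose $h=\Theta(\log\log n)$ with $H=2\ell+2\le\delta\log\log n$. There are then $O(\log n/\log\log n)$ stages.

For each seed $\sigma$, use Lemma~\ref{lem:sim} to search all names of $\Gamma_T$ for an answer vertex, and output the first value found. Some seed produces an answer vertex, and every answer vertex is correct. The algorithm halts and uses $O(\log n)$ space, so it runs in polynomial time.
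\end{proof}

\section{Conclusion}

We have shown that directed planar reachability is in L. In particular, this holds for grid graphs and layered grid graphs, and planar reachability is not NL-complete unless $\mathrm L=\mathrm{NL}$. The constants in the algorithm are very large, and we have not tried to reduce them.

Planarity is used for the duality between cycles and cuts, for counting poles, and for separators. The method therefore says nothing about general directed graphs. It also does not preserve path lengths. Two natural questions remain: whether distances in directed planar graphs can be computed in log-space, and whether reachability is in L for every class of graphs that excludes a fixed minor.

\end{document}
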